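\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\im}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bE}{\mathbf{E}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[From Tracy--Widom to Weibull tails]{The transition from Tracy--Widom to Weibull tails for every $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keep each point of the Airy$_\beta$ process independently with probability $\gamma$, and let $F_\beta(s,\gamma)$ be the distribution function of the largest point that is kept. For every $\beta>0$ we determine $F_\beta(s,\gamma)$ as $s\to-\infty$, uniformly in $\gamma\in[0,1]$, with all constants and with a relative error that is a negative power of $|s|$. The Weibull tail and the Tracy--Widom tail are joined by an oscillatory region, described by a Jacobi theta function whose modular parameter is proportional to $2/\beta$. We also find, to the same accuracy, the probability that exactly $k$ points lie above $s$, for $k$ from $0$ almost up to its mean. The proofs use the Riccati diffusion in place of a Riemann--Hilbert problem.
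\end{abstract}
\maketitle

\section{Introduction}

Fix $\beta>0$ and let $\lambda_1>\dots>\lambda_M$ have joint density proportional to
\begin{equation}\label{gbe}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i\e^{-\beta M\lambda_i^2/4}.
\end{equation}
Ram\'irez, Rider and Vir\'ag \cite{RRV} proved that the points $M^{2/3}(\lambda_i-2)$ converge as $M\to\infty$ to the Airy$_\beta$ process, whose top point has the Tracy--Widom law. Let $N(s)$ be the number of points of this process above $s$. If each point is kept independently with probability $\gamma$, the largest remaining point has distribution function
\[
F_\beta(s,\gamma)=\EE\,(1-\gamma)^{N(s)}=\sum_{k\ge0}\e^{-vk}\,\PP\big(N(s)=k\big),\qquad v=-\ln(1-\gamma)\in[0,\infty].
\]
Put $t=(-s)^{3/2}$. For $\gamma=1$ the left tail of $F_\beta$ is $\exp(-\beta t^2/24)$ to leading order, while for fixed $\gamma<1$ one expects the Weibull tail $\exp(-2vt/3\pi)$. Bohigas, de Carvalho and Pato \cite{BCP} saw numerically that oscillations appear in between.

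Bothner and Buckingham \cite{BB} asked how one tail turns into the other. They obtained the Weibull side with its constant, for $\beta=2$ when $v<t^{1/3-\epsilon}$ and for $\beta=1,4$ when $v$ is fixed. (Their $F_4(s,\gamma)$ is our $F_4(2^{-2/3}s,\gamma)$.) For $\beta=2$ the opposite side, $v\ge\frac{2\sqrt2}{3}t-O(\ln t)$, is due to Bothner \cite{B2}. The region in between, where elliptic functions were expected, was left open in \cite{BB}. These results rest on Painlev\'e II formulae for the classical values of $\beta$. In this paper we answer the question for all $\gamma$ and all $\beta>0$.

\subsection{Statement of results and discussion}
We use the notation
\[
h=\frac2\beta,\quad \omega=h+\frac1h,\quad m=\frac{h-1}2,\quad\kappa=\frac{2\sqrt2}{3h},\qquad r=-s,\quad t=r^{3/2},\quad b=\frac v{2\pi}.
\]
For $0\le v<\kappa t$ there are unique numbers $0\le p_-<p_+$ with
\begin{equation}\label{udef}
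p_-+p_+=r,\qquad hv=2\int_0^{p_-}\sqrt{\frac{(p_--p)(p_+-p)}{p}}\,\dd p.
\end{equation}
Let $\bK,\bK'$ be the complete elliptic integrals of the first kind with modulus $a=\sqrt{p_-/p_+}$, and put
\begin{gather}
E=p_-p_+,\quad D=(p_+-p_-)^2,\quad T=\frac{2\bK}{\sqrt{p_+}},\quad\Sigma=\frac{h\bK'}{2\pi\bK},\quad
n=\frac1\pi\int_{p_-}^{p_+}\sqrt{\frac{(p-p_-)(p_+-p)}{p}}\,\dd p,\notag\\
\Phi(r,v)=-\frac{rE}{3h}-\frac{vn}2-mv+\frac\omega{24}\ln\frac{E^4}{D}-\frac12\ln(TE).\label{Phi}
\end{gather}
As $v$ increases from $0$ to $\kappa t$, $n$ decreases from $2t/3\pi$ to $0$.

The constants involve the Barnes double gamma function
$\Gamma_2(x)=\exp\big(\partial_z\sum_{i,j\ge0}(x+i+j/h)^{-z}\big|_{z=0}\big)$, the sum being continued analytically in $z$. It satisfies \cite{Ba}
\begin{gather}
\Gamma_2(x)=(2\pi)^{-1/2}\,\Gamma(x)\,\Gamma_2(x+1/h),\qquad\Gamma_2(1/h)=h^{-1/2}\Gamma_2(1),\label{G2a}\\
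\ln\Gamma_2\Big(\frac{1+1/h}2+y\Big)=-\frac h2y^2\Big(\ln y-\frac32\Big)+\frac\omega{24}\ln y+O(y^{-2}),\qquad y\to\infty,\ |\arg y|\le\frac{3\pi}4.\label{G2b}
\end{gather}
Define
\begin{gather*}
\tau_\beta=2^{\frac{17}8-\frac{25\omega}{24}}h^{\frac14-\frac\omega{12}}\Gamma_2(1),\qquad
\mathcal A_\beta=(2\pi h)^{\frac12}(2h)^{-\frac\omega6}\Gamma_2(1)^2,\\
\mathcal B(v)=\mathcal A_\beta\,\frac{b^{\,hb^2+\frac12-\frac\omega6}\,\e^{\pi mb-\frac32hb^2}}{|\Gamma_2(1+\im b)|^2}.
\end{gather*}
By \eqref{G2b}, $\mathcal B(v)=\mathcal A_\beta(1+O(1/v))$ as $v\to\infty$. Finally, let
\[
Z_k(r)=r^{\frac{\omega-3}8}\exp\Big(-\frac{r^3}{12h}-m\kappa t\Big)\prod_{j=1}^k\Xi_{j/h}(r),\qquad
\Xi_\nu(r)=\frac{\Gamma(\nu)}{\sqrt{2\pi}}\Big(\frac{2^{7/2}t}{h}\Big)^{\frac12-\nu}\e^{\kappa t}.
\]

\begin{theo}\label{thm1}
For every $\beta>0$ there is $c>0$ such that the following hold as $s\to-\infty$, uniformly in $\gamma$. If $0<v\le\kappa t-t^{1/100}$, then
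\begin{equation}\label{mainA}
F_\beta(s,\gamma)=\mathcal B(v)\,\e^{\Phi(r,v)}\Big(\sum_{j\in\mathbb Z}\e^{-2\pi^2\Sigma j^2}\cos\big(2\pi j(n+m)\big)\Big)\big(1+O(t^{-c})\big).
\end{equation}
If $\kappa t-t^{1/100}\le v\le\infty$, then
\begin{equation}\label{mainB}
F_\beta(s,\gamma)=\tau_\beta\Big(\sum_{0\le k\le t^{1/100}}\e^{-vk}Z_k(r)\Big)\big(1+O(t^{-c})\big).
\end{equation}
\end{theo}

The sum in \eqref{mainA} is the theta function $\theta_3(n+m\,|\,\im h\bK'/\bK)$. Its minima become polynomially small as $v$ approaches $\kappa t$, and the error in \eqref{mainA} is relative there too. Behind Theorem \ref{thm1} is a statement about the unthinned process. For $0<k-m<2t/3\pi$ let $v_k$ solve $n(r,v_k)+m=k$, and put
\[
\mathcal W_k(r)=\big(2\pi\Sigma(r,v_k)\big)^{-1/2}\exp\big(\Phi(r,v_k)+kv_k\big).
\]

\begin{theo}\label{thm2}
For every $\beta>0$ and $\epsilon>0$ there is $c>0$ such that, as $s\to-\infty$ and uniformly in $k$,
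\[
\PP\big(N(s)=k\big)=\big(1+O(t^{-c})\big)\begin{cases}\tau_\beta Z_k(r),&0\le k\le t^{1/100},\\[2pt]
\mathcal A_\beta\mathcal W_k(r),&t^{1/120}\le k\le\frac{2t}{3\pi}-t^\epsilon.\end{cases}
\]
\end{theo}

For small $v/t$, formula \eqref{mainA} becomes elementary by \eqref{smallv} below.

\begin{cor}\label{cor}
For every $\beta>0$ and $\epsilon>0$ there is $c>0$ such that, uniformly for $0\le v\le t^{1/3-\epsilon}$,
\[
\ln F_\beta(s,\gamma)=-\frac{2vt}{3\pi}-\Big(\frac1{2\beta}-\frac14\Big)v+\frac{v^2}{2\beta\pi^2}\ln(4\beta t)+\ln\frac{\Gamma_2(1)^2}{|\Gamma_2(1+\im b)|^2}+O(t^{-c}).
\]
In particular $F_\beta(\gamma^{-2/3}s,\gamma)\to\exp(-\frac2{3\pi}(-s)^{3/2})$ as $\gamma\downarrow0$, for each $s<0$.
\end{cor}

\begin{rem}
For $\beta=2$ the ratio of double gamma functions is $G(1+\im b)G(1-\im b)$, as in \cite{BB}, and the factors $\Xi_j$ are those of \cite{B2}. For $\beta=1,2,4$ the constant $\tau_\beta$ takes the known values $2^{-11/48}\e^{\zeta'(-1)/2}$, $2^{1/24}\e^{\zeta'(-1)}$ and $2^{-37/48}\e^{\zeta'(-1)/2}$. None of these facts is used in the proofs. The exponents $1/100$ and $1/120$ are not optimal, and we do not treat $k$ above its mean.
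\end{rem}

\begin{rem}
A theta function was predicted for the thinned bulk process by Dyson \cite{Dy}, and was proved for the sine kernel in \cite{BDIK}. Its origin in an integer filling fraction is explained in \cite{BDE} and established for finite multi-cut $\beta$-ensembles in \cite{BG}. At the soft edge, the elliptic asymptotics of the Ablowitz--Segur solution are in \cite{B1}. Leading-order estimates for growing $v$ appear in \cite{CG} for $\beta=2$ and \cite{Kim} for $\beta=1$, and a large deviation principle for the Airy process is proved in \cite{Zh}. For general $\beta$, Forrester and Witte \cite{FW} conjectured $\ln\PP(N(s)=k)$ through the logarithmic term. Theorem \ref{thm2} confirms their formula for fixed $k$ and gives the further terms that appear when $k$ grows. The endpoint $k=0$ was predicted in \cite{BEMN}. Constants of the type in Corollary \ref{cor} have recently been obtained for the circular ensembles in \cite{CMNN}.
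\end{rem}

\subsection{Diffusion formulae for $F_\beta(s,\gamma)$}
For $r\in\mathbb R$ and $w\in(-\infty,\infty]$ let $W$ solve
\begin{equation}\label{sde}
\dd W=(x-r-W^2)\,\dd x+\sqrt{2h}\,\dd B,\qquad x\ge0,\quad W|_{x=0}=w,
\end{equation}
and restart at $+\infty$ after each explosion to $-\infty$. By \cite[Section 3]{RRV}, if $w=+\infty$ the number of explosions is $N(-r)$. This holds jointly for finitely many $r$ when the same Brownian motion $B$ is used.

We index the path by the decreasing \emph{clock} $\varrho=r-x$, and write $N_\varrho$ for the number of explosions up to clock $\varrho$. Let $P_k(r,w)$ be the probability of exactly $k$ explosions in all, and put
\[
U_v=\sum_k\e^{-vk}P_k\quad(\Re v\ge0),\qquad f_k(r)=P_k(r,+\infty),\qquad F_v(r)=U_v(r,+\infty).
\]
Thus $F_v(r)=F_\beta(s,\gamma)$. Solutions driven by the same noise stay ordered, so $P_0$ and $U_v$ (for $v\ge0$) are nondecreasing in $w$.

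Call $X(r,w)$ \emph{$v$-twisted} if $X(r,-\infty)=\e^{-v}X(r,+\infty)$; the function $U_v$ is an example. Smoothness will include smoothness in $1/w$ at $w=\pm\infty$. With primes for $w$-derivatives, put
\[
A=r+w^2,\qquad\mathcal DX=hX''-AX'-\partial_rX,\qquad\cR[X]=\mathcal DX/X.
\]
The equation $\mathcal DX=0$ is that of Bloemendal and Vir\'ag \cite{BV}.

\begin{lem}\label{tilt}
Let $v\ge0$, and let $V>0$ be smooth and $v$-twisted, with $\int_{r_1}^r\sup_w|\cR[V]|\le1$. Then the density
\begin{equation}\label{Q}
\e^{-vN_{r_1}}\frac{V(r_1,W(r_1))}{V(r,w)}\exp\Big(-\int_{r_1}^r\cR[V](\varrho,W(\varrho))\,\dd\varrho\Big)
\end{equation}
defines a probability measure $\QQ$, under which $B$ has drift $\sqrt{2h}\,(\ln V)'$. Let $\Re v'=v$, and let $X$ be a multiple of $U_{v'}$ plus a smooth $v'$-twisted function $X_1$. Then for any stopping clock $\varrho_*\in[r_1,r]$,
\[
\frac XV(r,w)=\EE^\QQ\Big[\e^{(v-v')N_{\varrho_*}+\int_{\varrho_*}^r\cR[V]}\,\frac XV\big(\varrho_*,W(\varrho_*)\big)\Big]+O\Big(\int_{r_1}^r\sup_w\frac{|\mathcal DX_1|}{V}\Big).
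\]
\end{lem}
\begin{proof}
The twist makes $\e^{-v'N_\varrho}X_1(\varrho,W(\varrho))$ continuous at explosions, and by It\^o's formula its drift is $\e^{-v'N_\varrho}\mathcal DX_1$. The same process built from $U_{v'}$ is a martingale by the Markov property. Applied to $V$, the first fact shows that \eqref{Q} is the final value of a bounded martingale. The rest is Girsanov's theorem and optional stopping.
\end{proof}

\subsection{Overview and outline}
We construct explicit approximate solutions of $\mathcal DX=0$ and control the error by Lemma \ref{tilt}. A change of measure of this kind was used for gap probabilities in \cite{RRV,VV}. Here the tilted path explodes repeatedly until the clock reaches $\kappa t=v$, and is then trapped near $w=0$.

Section \ref{sec:few} treats the trapped path and the last few explosions, and gives $f_k$ for small $k$ up to one unknown constant. Section \ref{sec:ell} builds an elliptic parametrix $V_v$ for the exploding path. The functions $V_{v+2\pi\im j}$ all have the same twist, and in Section \ref{sec:osc} we show that $U_v$ is close to their sum. This produces the theta function. Section \ref{sec:small} treats small $v$ up to an unknown function $\mathcal C(v)$, which Section \ref{sec:const} evaluates by comparison with the circular ensemble. The two unknowns are matched in Section \ref{sec:end}. The letters $c,C$ denote positive constants that depend on $\beta$ and may change from line to line.

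\section{WKB analysis and the case of few points}\label{sec:few}

\subsection{The basic recursion}
Let $p(r,w)$ solve $p^2-Ap+E=0$ for some function $E(r)$. Put $R=A-2p$ and let $S_0'=p$. Suppose that, for some functions $\mu_1,\mu_2$ of $r$,
\begin{align}
RS_1'&=hp'-\partial_rS_0-\mu_1,\label{H1}\\
RS_2'&=S_1'^2+hS_1''-\partial_rS_1-\mu_2.\label{H2}
\end{align}
If $h\ln V=\int(\mu_1+\mu_2-E)\,\dd r+S_0+S_1+S_2$, substitution gives
\begin{equation}\label{H3}
h\cR[V]=2S_1'S_2'+S_2'^2+hS_2''-\partial_rS_2.
\end{equation}
If $S_2$ and $\mu_2$ are left out, then $h\cR[V]=S_1'^2+hS_1''-\partial_rS_1$.

In this section $E=r^2/4$. Put $y=w/\sqrt{2r}$, $Y=\sqrt{1+y^2}$ and
\[
S^\pm=\frac{rw}2+\frac{w^3}6\mp\frac{(2r+w^2)^{3/2}}6,\qquad
g_\nu(y)=y^{-\nu}Y^{-\frac12}\Big(\frac{y+Y}2\Big)^{1-\frac1{2h}}(1+Y)^{\nu-\frac mh}.
\]
Then $S^\pm(\pm\infty)=0$ and $g_\nu(+\infty)=1$. Differentiation shows that \eqref{H1} holds with $R=\pm w\sqrt{2r+w^2}$ and
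\begin{equation}\label{outer}
\begin{aligned}
S_0&=S^+,&S_1&=h\ln g_\nu(y),&\mu_1&=\sqrt{2r}\,(h\nu-m)&&(w>0),\\
S_0&=S^-,&S_1&=h\ln g_{1-\nu}(-y),&\mu_1&=\sqrt{2r}\,(h\nu-m-1)&&(w<0).
\end{aligned}
\end{equation}
Let $S^*=S^+$ for $w\ge0$ and $S^*=S^--h\kappa t$ for $w\le0$. Thus $S^*=-\int_w^\infty p\,\dd w$ for the smaller root $p$, and $-h\kappa t\le S^*\le0$.

\subsection{Paths without explosion}
\begin{prop}\label{k0}
There is $c_0>0$ such that $f_0(r)=c_0Z_0(r)(1+O(1/t))$. Moreover $P_0\le CZ_0\e^{S^*/h}$ for large $r$.
\end{prop}
\begin{proof}
For $\nu=0$ the first line of \eqref{outer} is smooth on all of $\mathbb R$. The right side of \eqref{H2} must vanish at $w=0$. Since $(\ln g_0)_y=1-\frac1{2h}$ and $(\ln g_0)_{yy}=\frac1{4h}-\frac34$ at $y=0$, this gives $\mu_2=h(\omega-3)/8r$. Normalize $S_2(+\infty)=0$. Then $tS_2$ is a function of $y$ whose first two derivatives are $O(Y^{-2})$. By \eqref{H3}, the function $V=Z_0g_0\e^{(S^++S_2)/h}$ has $\cR[V]=O(r^{-5/2})$, uniformly in $w$, for $r\ge1$.

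Let $\QQ$ be the law of the diffusion with drift $-A+2h(\ln V)'=-w\sqrt{2r+w^2}+O(1)$. It does not explode. Girsanov's theorem, localized away from $-\infty$, shows that $H=P_0/V$ satisfies
\begin{equation}\label{Hk0}
H(r,w)=\EE^\QQ\big[H(r_1,W(r_1))\big]\,\e^{O(r_1^{-3/2})},\qquad1\le r_1\le r.
\end{equation}

Next we bound $H$. Started from $w\ll0$ at clock $1$, the solution of \eqref{sde} explodes within time $C/|w|$ unless $|B|$ exceeds $c|w|$ during that time. Hence $P_0(1,w)\le C\e^{-c|w|^3}$ for $w<0$. So $H(1,w)\le C\Psi(w)$, where $\Psi=\e^{\alpha|w|^3}$ with some $0<\alpha<1/3h$. For $1\le r\le2$ the generator of $\QQ$ maps $\Psi$ to at most $C-c\Psi(\ln\Psi)^{4/3}$. By Jensen's inequality, $\EE^\QQ\Psi(W(1))$ is therefore bounded uniformly over starting points at clock $2$. Since $H(1,\cdot)$ is bounded below on compact sets, \eqref{Hk0} gives $c\le H\le C$ for all $r\ge2$.

The difference $\Delta>0$ of two independent $\QQ$-paths has drift at most $C-\Delta^2/4$. So in each unit of time they meet with probability at least $c$, wherever they start. Couple them after they meet and use \eqref{Hk0} with $r_1=r/2$. This shows that $H(r,\cdot)$ has oscillation $O(1/t)$, and then \eqref{Hk0} gives $H=c_0+O(1/t)$ with $c_0>0$. Finally $V\le CZ_0\e^{S^*/h}$, because $S^+-S^*\le-cty^2$ for $w<0$.
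\end{proof}

\subsection{Local analysis near $w=0$}
Put $\Lambda_\nu(r)=-r^2/4h+\sqrt{2r}\,(\nu-m/h)$.

\begin{lem}\label{neck}
For large $r$ and $1/4h\le\nu\le r^{1/8}$ there is a smooth function $\Pi_\nu(r,w)>0$ such that, uniformly in $\nu$ and $w$,
\[
\Pi_\nu(r,+\infty)=1,\quad\Pi_\nu(r,-\infty)=\Xi_\nu^{-1},\quad\cR[\Pi_\nu]=\Lambda_\nu+O(\nu^2),\quad\ln\Pi_\nu=S^*/h+O(\nu\ln t).
\]
\end{lem}
\begin{proof}
For $\pm w\ge1$ use $O^+=\e^{S^+/h}g_\nu(y)$ and $O^-=\Xi_\nu^{-1}\e^{S^-/h}g_{1-\nu}(-y)$. There $S_1'=O(\nu)$, $S_1''=O(\nu)$ and $\partial_rS_1=O(\nu/r)$. Also $\partial_r\ln\Xi_\nu=\sqrt{2r}/h+O(\nu/r)$. So \eqref{outer} gives $\cR[O^\pm]=\Lambda_\nu+O(\nu^2)$.

For $|w|\le2$ use the parabolic cylinder function:
\[
I=2^{\nu-\frac32+\frac1h}\Big(\frac{2^{3/2}t}h\Big)^{\frac\nu2}\exp\Big(-\frac{\kappa t}2+\frac{rw}{2h}+\frac{w^3}{6h}\Big)D_{-\nu}(z),\qquad z=\frac{(2r)^{1/4}w}{\sqrt h}.
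\]
Let $\ell=\partial_z\ln D_{-\nu}$. Weber's equation reads $\ell_z+\ell^2=z^2/4+\nu-\frac12$, and it yields
\[
\cR[I]=\Lambda_\nu-\frac{w^4}{4h}+\Big(1-\frac1{2h}\Big)w-\frac{z\ell}{4r}+O(\nu/r).
\]
The representation $D_{-\nu}(z)=\Gamma(\nu)^{-1}\e^{-z^2/4}\int_0^\infty x^{\nu-1}\e^{-zx-x^2/2}\,\dd x$ gives, for $z\asymp r^{1/4}$,
\[
D_{-\nu}(z)=z^{-\nu}\e^{-z^2/4}\Big(1+O\Big(\frac{\nu^2}{z^2}\Big)\Big),\qquad
D_{-\nu}(-z)=\frac{\sqrt{2\pi}}{\Gamma(\nu)}z^{\nu-1}\e^{z^2/4}\Big(1+O\Big(\frac{\nu^2}{z^2}\Big)\Big),
\]
and $\ell(\pm z)=-z/2+O(\nu/z)$. For all $|w|\le2$ it gives $\ln D_{-\nu}(z)=-z|z|/4+O(\nu\ln t)$. At an interior extremum of $\ell$ we have $\ell^2=z^2/4+\nu-\frac12$. Hence $\ell=O(r^{1/4})$ on $|w|\le2$, and $\cR[I]=\Lambda_\nu+O(1)$.

On $1\le|w|\le2$ we have
\[
g_\nu(|y|)=2^{\nu-\frac32+\frac1h}|y|^{-\nu}\big(1+O(r^{-1/2})\big),\qquad\frac{(2r+w^2)^{3/2}}{6h}=\frac{\kappa t}2+\frac{z^2}4+O(r^{-1/2}),
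\]
and the first formula also holds with $1-\nu$ in place of $\nu$. The prefactors of $I$ and $O^-$ are chosen so that $\delta=\ln(O^\pm/I)$ satisfies $\delta=O(\nu^2r^{-1/2})$ and $\delta'=O(\nu)$ there. Let $\chi(w)$ be a smooth cutoff, equal to $0$ for $|w|\le1$ and to $1$ for $|w|\ge2$, and put $\Pi_\nu=I^{1-\chi}(O^\pm)^\chi$. Then
\[
\cR[\Pi_\nu]=(1-\chi)\cR[I]+\chi\cR[O^\pm]+h\big\{\delta(\chi''+2z'\ell\chi')+2\chi'\delta'+((\chi\delta)')^2-\chi\delta'^2\big\}.
\]
Since $z'\ell=O(r^{1/2})$, the term in braces is $O(\nu^2)$. The estimate of $\ln\Pi_\nu$ holds for each piece.
\end{proof}

\subsection{Comparison with sub- and supersolutions}
Let $k_*=\lfloor t^{1/100}\rfloor$. For $j\in\{1,\frac32,2,\dots\}$ define
\[
\bar Z_j=\bar Z_{j-1}\Xi_{\nu_j},\qquad\nu_j=\min(j,k_*)/h,
\]
starting from $\bar Z_0=Z_0$ and $\bar Z_{1/2}=Z_0\e^{\kappa t/2}$, and let $\nu_{1/2}=1/2h$. Thus $\bar Z_k=Z_k$ for integers $k\le k_*$.

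\begin{prop}\label{few}
Uniformly for $0\le k\le k_*$ we have $f_k(r)=c_0Z_k(r)(1+O(t^{-c}))$. For all $k\ge0$ and all $w$,
\begin{equation}\label{crude}
f_k(r)\le C\,2^{(k-k_*)_+}\bar Z_k,\qquad P_k(r,w)\le2^{(k-k_*)_+}\bar Z_k\exp\big(S^*/h+Ck_*\ln t\big).
\end{equation}
\end{prop}
\begin{proof}
The case $k=0$ is Proposition \ref{k0}. Fix $r$, and with it $k_*$, $\epsilon=t^{-1/12}$ and $r_0=r^{1/3}$. For clocks $\varrho\in[r_0,r]$ and $j\ge\frac12$ put
\[
V_j^\pm(\varrho,w)=\e^{\pm C_1j\epsilon\ln t}\,\bar Z_j(\varrho)\,\Pi_{\nu_j\mp\epsilon}(\varrho,w),
\]
and put $V_0^\pm(\varrho,+\infty)=Z_0(\varrho)$. We use $V_j^-$ only for $j\le k_*$.

We have $\partial_\varrho\ln\bar Z_j=\Lambda_{j/h}+O(jk_*/\varrho)$ and $\epsilon\sqrt\varrho\gg k_*^2$. So Lemma \ref{neck} gives $\pm\cR[V_j^\pm]\le0$. Also $\partial_\nu\ln\Xi_\nu=O(\ln t)$. So if $C_1$ is large, then
\[
\pm\big(V_j^\pm(\varrho,-\infty)-V_{j-1}^\pm(\varrho,+\infty)\big)\ge0\qquad(j\ge1).
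\]
Hence $V^+_{j-N_\varrho}(\varrho,W(\varrho))$ is a supermartingale, and the same process with $V^-$ is a submartingale. At clock $r_0$ we have $V_j^+\ge\e^{-Cr}$ and $V_j^-\le\e^{Cr}$.

Let $\varrho_k$ be the clock of the $k$th explosion, or $-\infty$ if there is none. Optional stopping gives
\[
V_k^-(r,w)-\e^{Cr}\PP(\varrho_k<r_0)\le\EE\big[Z_0(\varrho_k);\varrho_k\ge r_0\big]\le V_k^+(r,w).
\]
Starting instead from $j=k-\frac12$ and killing the process at $\varrho_k$, we get
\[
\PP(\varrho_k<r_0)\le\e^{Cr}V^+_{k-1/2}(r,w)\le\e^{-\kappa t/3}V_k^+(r,w).
\]
By the Markov property, $P_k(r,w)$ differs from $\EE[f_0(\varrho_k);\varrho_k\ge r_0]$ by at most $\PP(\varrho_k<r_0)$. Now apply Proposition \ref{k0} and note that $k_*\epsilon\ln t=O(t^{-c})$.
\end{proof}

\section{The elliptic parametrix and differential identities}\label{sec:ell}

\subsection{Construction}
For $0\le E<r^2/4$ take $R=\sqrt{A^2-4E}>0$ and $p=(A-R)/2$. Then
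\[
w^2=\frac{(p_--p)(p_+-p)}p,\qquad p'=-\frac{2wp}R.
\]
So \eqref{udef} says that $u:=hv$ equals $u(r,E)=\int_{\mathbb R}p\,\dd w$. Subscripts on $u$ denote derivatives of this function of $(r,E)$. All other $r$- and $u$-derivatives are taken in the variables $(r,u,w)$.

In the coordinate $\chi=\sqrt{p_+}\int_w^\infty\dd w/R$ we have $p=p_-\operatorname{sn}^2(\chi,a)$, $0\le\chi\le2\bK$. Hence $T=\int_{\mathbb R}\dd w/R$. Write $\langle f\rangle=T^{-1}\int_{\mathbb R}f\,\dd w/R$. From $\partial p/\partial E=1/R$ and $\partial p/\partial r|_E=-p/R$ we find
\[
u_E=T,\qquad E_r=\langle p\rangle=p_+(1-\bE/\bK),\qquad p_r=(E_r-p)/R,
\]
where $\bE$ is the complete integral of the second kind.

Let $S_0=-\int_w^\infty p\,\dd w$ and $\dot S=\partial_rS_0$. The function $\dot S$ vanishes at $w=\pm\infty$ and is odd. With $\mu_1=0$, equation \eqref{H1} therefore has an even solution vanishing at $\pm\infty$, namely
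\[
S_1=hS_{11}+S_{10},\qquad S_{11}=-\frac12\ln\Big(1-\frac{p^2}E\Big),\qquad S_{10}=\int_w^\infty\frac{\dot S}R\,\dd w.
\]
With $\mu_2=\langle S_1'^2+hS_1''-\partial_rS_1\rangle$, equation \eqref{H2} also has a solution vanishing at $\pm\infty$. The parametrix is the smooth $v$-twisted function
\[
V_v(r,w)=\exp\big(\Phi(r,v)+(S_0+S_1+S_2)/h\big).
\]
To apply \eqref{H3} we have to check that $h\,\partial_r\Phi=\mu_2-E$.

\subsection{Differential identities}
Let $q=\e^{-\pi\bK'/\bK}$ and $\mathcal F=\frac13rE+\frac12un$.

\begin{lem}\label{ident}
We have $n_r=E_u=1/T$, $\;n_u=(\ln q)/2\pi^2=-\Sigma/h$ and $\dd\mathcal F=E\,\dd r+n\,\dd u$. Moreover
\begin{equation}\label{mu2}
\mu_2=\partial_r\Big[\frac{h^2+1}{24}\ln\frac{E^4}D-\frac h2\ln(TE)\Big].
\end{equation}
In particular $h\,\partial_r\Phi=\mu_2-E$.
\end{lem}
\begin{proof}
As a function of $(r,E)$, $n$ has partial derivatives $\sqrt{p_+}\,\bE'/\pi$ and $-\bK'/(\pi\sqrt{p_+})$. This gives $n_u$, and Legendre's relation gives $n_r=1/T$. So $E\,\dd r+n\,\dd u$ is closed. It is homogeneous of degree $3$ when $r$ has weight $1$ and $u$ has weight $3/2$, and Euler's identity shows that it equals $\dd\mathcal F$.

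Next, $u_{rr}=2E\int R^{-3}\dd w=Eu_{EE}$. Differentiate the homogeneity relation $ru_r+2Eu_E=\frac32u$ in $r$ and in $E$, and use $u_r=-TE_r$. Solving the two equations gives
\begin{equation}\label{PF}
u_{rE}=-\frac T4\,\partial_r\ln D,\qquad ru_{EE}=-\frac T2\,\partial_r\ln E-2u_{rE}.
\end{equation}
Write $\mu_2=h^2\alpha_2+h\alpha_1+\alpha_0$. We use $S_{11}'=(w-R'/2)/R$, $\;S_{10}'=-\dot S/R$ and $R'=2wA/R$.

\emph{The coefficient $\alpha_2$.} Integration by parts gives $\alpha_2=\langle S_{11}'^2+S_{11}''\rangle=-4ET^{-1}\int w^2R^{-5}\dd w$. Since $wR^{-5}$ is the derivative of $(A/R-A^3/3R^3-2/3)/32E^2$, another integration by parts gives
\[
\alpha_2=\frac1{8ET}\int\Big(\frac{4p}{3R}-\frac{4EA}{3R^3}\Big)\dd w=\frac{E_r}{6E}+\frac{u_{rE}}{6T}=\frac1{24}\,\partial_r\ln\frac{E^4}D.
\]

\emph{The coefficient $\alpha_1$.} Using $(p/R)'=-4Ew/R^3$ and $\dot S'=p_r$, we find
\[
\langle2S_{11}'S_{10}'+S_{10}''\rangle=-\frac2T\int\frac{w\dot S}{R^3}\,\dd w=\Big\langle\frac{p(p-E_r)}{2ER}\Big\rangle,\qquad
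\partial_rS_{11}=\frac{E_r-p}{R^2}-\frac{pE_r}{2ER}.
\]
So $\alpha_1=\langle p^2/(2ER)+(p-E_r)/R^2\rangle$. Now $p^2=E-pR$ and $\partial_r\ln T=-\langle1/R+2(p-E_r)/R^2\rangle$. Hence $\alpha_1=-\frac12\partial_r\ln(TE)$.

\emph{The coefficient $\alpha_0$.} We have $\partial_r(1/TR)=\partial_r\partial_up=\partial_u\dot S'$ and $\partial_u(1/R)=2/(TR^3)$. Therefore
\[
\alpha_0=\langle S_{10}'^2-\partial_rS_{10}\rangle=\frac12\,\partial_u\int\frac{\dot S^2}R\,\dd w-\partial_r\langle S_{10}\rangle.
\]
In terms of Jacobi's zeta and theta functions, $\dot S=-\sqrt{p_+}\operatorname{zn}\chi$ and $S_{10}=-\ln(\Theta(\chi)/\Theta(0))$. We use the product formula for $\Theta$ and the classical identities
\begin{gather*}
\operatorname{zn}\chi=\frac{2\pi}\bK\sum_{j\ge1}\frac{q^j\sin(j\pi\chi/\bK)}{1-q^{2j}},\qquad
\prod_{j\ge1}(1-q^{2j-1})^6=2q^{1/4}\sqrt{\frac{1-a^2}a},\\
1-24\sum_{j\ge1}\frac{q^{2j}}{(1-q^{2j})^2}=\frac{4\bK^2}{\pi^2}\Big(\frac{3\bE}\bK-2+a^2\Big).
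\end{gather*}
They give
\[
\int\frac{\dot S^2}R\,\dd w=\frac{\pi^2}{3T}-\frac{rT+3u_r}3,\qquad\langle S_{10}\rangle=\frac1{12}\ln\frac{16qD}E.
\]
The terms in $q$ cancel, because $\partial_u(1/T)=n_{ur}=\partial_r\ln q/2\pi^2$. What remains is
\[
\alpha_0=-\frac{ru_{EE}+3u_{rE}}{6T}-\frac1{12}\,\partial_r\ln\frac DE,
\]
and this equals $\alpha_2$ by \eqref{PF}.
\end{proof}

\subsection{Error estimates}
Put $L=1+\ln(r^2/D)$. From the definitions,
\[
n\asymp D/\sqrt r,\qquad T\asymp L/\sqrt r,\qquad\Sigma\ge c/L.
\]
At fixed $v$, $n$ increases and $L$ decreases with $r$.

\begin{lem}\label{est}
Let $n=n(r,v)\ge1$. The functions $S_0,S_1,S_2,\mu_2$ continue analytically from $v$ to $v+\zeta$ for $|\zeta|\le cn$, and there
\begin{equation}\label{est1}
|S_1|+|S_2|\le CL^3,\qquad\int_r^\infty\sup_w\big|\cR[V_{v+\zeta}]\big|\,\dd\varrho\le CL^5/n.
\end{equation}
If $d=\min(v,n)$ and $|\zeta|\le cd$, then $\Sigma(r,v+\zeta)=\Sigma+O(|\zeta|/d)$ and
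\begin{align}
\Phi(r,v+\zeta)&=\Phi(r,v)-(n+m)\zeta+\tfrac12\Sigma\zeta^2+O\big((|\zeta|+|\zeta|^3)/d\big),\label{est2}\\
\ln(V_{v+\zeta}/V_v)&=\Phi(r,v+\zeta)-\Phi(r,v)-\zeta\chi/2\bK+O\big((|\zeta|+|\zeta|^2)L^3/n\big).\label{est3}
\end{align}
\end{lem}
\begin{proof}
Since $S_j(r,u,w)=t^{1-j}S_j(1,u/t,w/\sqrt r)$, we first take $r=1$. Then $R^2=D+2w^2+w^4$. Put $\rho=\sqrt D+|w|$. Let $r$ and $E$ vary over complex discs of radius $cD$, and let $|\Im w|\le c\rho$. Then $|R|\asymp\rho(1+|w|)$, the ratio of $T$ to its value at the centre is close to $1$, and $|u_r|\le C|T|$. By the implicit function theorem, $E$ is analytic in $(r,u)$ on a polydisc of radius $cD$.

On these domains $\dot S=O(L)$ and $p'=O(1)$. So \eqref{H1} gives $S_1'=O(L/|R|)$ and $S_1=O(L^2)$. By Cauchy's estimate, a $w$-derivative costs a factor $1/\rho$ and an $r$-derivative costs $1/D$. Thus the right side of \eqref{H2} is $O(L^2/D)$. It follows that $S_2'=O(L^2/(D|R|))$ and $S_2=O(L^3/D)$, and \eqref{H3} is $O(L^4/D^2)$.

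Undoing the scaling, $\cR[V_{v+\zeta}]=O(\sqrt r\,L^4/n^2)$. Since $\dd r=T\,\dd n$, this proves \eqref{est1}. Cauchy's estimate in $u$ and the identity $\partial_uS_0=-\chi/2\bK$ give \eqref{est3}. On the disc $|\zeta|\le cd$ the functions $\ln E$, $\ln D$, $\ln T$ and $\ln q$ change by $O(1)$. The remaining claims follow from Cauchy's estimate and Lemma \ref{ident}.
\end{proof}

\subsection{The two degenerations}
Near $u=0$ the functions $E/u$ and $q/u$ are analytic, with $E\sim u\sqrt r/\pi$ and $q\sim u/16\pi t$. Integrating $n_u$ twice, we get $\Phi(r,v)=\Phi_0(r,v)+\Phi_1(v)$, where
\[
\Phi_1(v)=hb^2\Big(\ln\frac8{hb}+\frac32\Big)-mv+\frac\omega6\ln(2hb)-\frac12\ln(2\pi hb)
\]
and $\Phi_0$ is analytic for $|v|\le ct$. Put $V_v^0=\e^{-\Phi_1(v)}V_v$ and $w=\sqrt r\cot\theta$ with $0\le\theta\le\pi$. Then
\begin{equation}\label{smallv}
\ln V_v^0=-\frac{2vt}{3\pi}+hb^2\ln t-\frac{v\theta}\pi+O\Big(\frac{|v|+|v|^3}t\Big),\qquad\cR[V^0_v]=O(r^{-5/2}),\qquad|v|\le ct.
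\end{equation}
The first expansion can be differentiated in $\theta$, and at $\theta=0$ it describes $\Phi_0$.

At the other end, as $n/t\to0$, we have
\begin{equation}\label{sep}
E\sim\frac{r^2}4,\qquad D\sim4\sqrt{2r}\,n,\qquad2\pi\Sigma T\sim\pi h\sqrt{\frac2r},\qquad
\frac{\partial u}{\partial n}=-\frac{2\pi\bK}{\bK'}\sim\ln\frac n{2^{7/2}t},
\end{equation}
each with relative error $O(\sqrt{n/t})$.

\section{Extraction of asymptotics in the oscillatory region}\label{sec:osc}

Let $\varphi_\Sigma$ be the centred Gaussian density of variance $\Sigma$. By Poisson summation,
\begin{equation}\label{theta}
\vartheta(\sigma):=\sum_{k\in\mathbb Z}\e^{-\im\sigma k}\varphi_\Sigma(k-n-m)=\sum_{j\in\mathbb Z}\e^{-\im(\sigma+2\pi j)(n+m)-\frac12\Sigma(\sigma+2\pi j)^2}.
\end{equation}
Thus $\vartheta(0)$ is the sum in \eqref{mainA}. With $c_0$ from Proposition \ref{k0}, put
\begin{equation}\label{Adef}
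\mathcal A=c_0\,\Gamma_2(1)\sqrt\pi\;2^{\frac{7\omega-13}8}h^{\frac14-\frac\omega{12}}.
\end{equation}

\begin{lem}\label{saddle}
\textup{(a)} If $\min(v,n)\ge t^\epsilon$ and $|k-n-m|\le\ln^2t$, then
\[
\e^{-vk}\mathcal W_k=\e^{\Phi(r,v)}\varphi_\Sigma(k-n-m)\big(1+O(t^{-\epsilon/2})\big).
\]
\textup{(b)} If $t^{1/200}\le k\le t^{1/100}$, then $c_0Z_k=\mathcal A\,\mathcal W_k(1+O(t^{-c}))$.
\end{lem}
\begin{proof}
(a) We have $\partial_vn=-\Sigma$ and $c/\ln t\le\Sigma\le C\ln t$. So $\zeta=v_k-v$ is $O(\ln^3t)$, and $k-n-m=-\Sigma\zeta+O(\zeta^2/d)$. Insert this in \eqref{est2}.

(b) Now let $n=k-m$, and put
\[
\Psi=-\frac{r^3}{12h}+\kappa tn+\frac{n^2}{2h}\Big(\ln\frac n{2^{7/2}t}-\frac32\Big).
\]
At fixed $r$ we have $\partial_n(un-\mathcal F)=u$. So \eqref{sep} gives $(un-\mathcal F)/h=\Psi+O(t^{-1/4})$, and then
\[
\mathcal W_k=2^{\frac34-\frac{7\omega}{16}}(\pi h)^{-\frac12}\,t^{\frac{5\omega}{24}-\frac12}n^{-\frac\omega{24}}\e^\Psi\big(1+O(t^{-c})\big).
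\]
By \eqref{G2a}, $\prod_{j=1}^k\Gamma(j/h)=(2\pi)^{k/2}\Gamma_2(1/h)/\Gamma_2((k+1)/h)$. Apply \eqref{G2b} with $y=n/h$ and use $m^2/2h=(\omega-2)/8$. The result is
\[
Z_k=\Gamma_2(1/h)\Big(\frac{2^{7/2}}h\Big)^{\frac{\omega-2}8}h^{\frac\omega{24}}\,t^{\frac{5\omega}{24}-\frac12}n^{-\frac\omega{24}}\e^\Psi\big(1+O(t^{-c})\big).
\]
The quotient of the two prefactors is $\mathcal A/c_0$.
\end{proof}

\begin{prop}\label{osc}
If $v$ is large, $n(r,v)\ge2v^{1/150}$ and $|\sigma|\le\pi$, then uniformly in $r$ and $\sigma$,
\[
F_{v+\im\sigma}(r)=\mathcal A\,\e^{\Phi(r,v)}\big(\vartheta(\sigma)+O(v^{-c})\big).
\]
\end{prop}
\begin{proof}
Let $n_1=v^{1/150}$, and let $r_1<r_2$ be the clocks at which $n=n_1$ and $n=2n_1$. On $[r_1,r_2]$ we have $t\asymp v$, and for $r\ge r_1$ we have $L\le C\ln v$. Put
\[
X_1=\mathcal A\sum_{|j|\le\ln^2v}V_{v+\im\sigma+2\pi\im j},\qquad X=U_{v+\im\sigma}-X_1.
\]
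By \eqref{est2} and \eqref{est3}, for $r\ge r_1$ each term of the sum has modulus at most $2V_v$, and
\begin{equation}\label{X1}
X_1(r,+\infty)=\mathcal A\,\e^{\Phi(r,v)}\big(\vartheta(\sigma)+O(v^{-c})\big).
\end{equation}
So it suffices to prove $|X|\le Cv^{-c}V_v$ for $r\ge r_2$.

\emph{Step 1: matching on $[r_1,r_2]$.} For $|k-n-m|\le\ln^2t$, Proposition \ref{few} and Lemma \ref{saddle} give
\[
\e^{-vk}f_k=\mathcal A\,\e^\Phi\varphi_\Sigma(k-n-m)\big(1+O(v^{-c})\big).
\]
The sequence $\ln(\e^{-vk}Z_k)$, $0\le k\le k_*$, has second differences at most $-1$, and $n\ll k_*$. Together with \eqref{crude}, this shows that all other $k$ contribute $O(v^{-c}\e^\Phi)$ to $F_{v+\im\sigma}$. Comparing with \eqref{X1}, we obtain
\begin{equation}\label{step1}
|X(\varrho,+\infty)|\le Cv^{-c}V_v(\varrho,+\infty),\qquad r_1\le\varrho\le r_2.
\end{equation}
Summing the second bound in \eqref{crude} in the same way gives $U_v\le\exp(\Phi+S^*/h+Ck_*\ln v)$ at clock $r_1$. Since $p$ increases with $E$, we have $S_0\ge S^*$. So by \eqref{est1},
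\begin{equation}\label{step1b}
|X(r_1,w)|\le\exp\big(Cv^{1/100}\ln v\big)V_v(r_1,w)\qquad\text{for all }w.
\end{equation}

\emph{Step 2: an explosion occurs in $[r_1,r_2]$.} Let $\QQ$ be the measure \eqref{Q} for $V_v$, started from $(r_2,w)$. Let $\zeta=c_1n_1$ with $c_1$ small. The density \eqref{Q} for $V_{v+\zeta}$ also has mean one, so
\[
\EE^\QQ\Big[\e^{-\zeta N_{r_1}}\frac{V_{v+\zeta}}{V_v}\big(r_1,W(r_1)\big)\Big]\le C\,\frac{V_{v+\zeta}}{V_v}(r_2,w).
\]
By Lemma \ref{est}, $\ln(V_{v+\zeta}/V_v)=-n\zeta+O(\zeta^2)$ at both clocks. Hence, uniformly in $w$,
\[
\QQ(N_{r_1}=0)\le\exp(-n_1\zeta+C\zeta^2)\le\exp(-cv^{1/75}).
\]

\emph{Step 3: propagation.} Start from any $r\ge r_2$. Apply Lemma \ref{tilt} with $V=V_v$, stopping at the first explosion in $[r_1,r_2]$, or at $r_1$ if there is none. By \eqref{step1}, \eqref{step1b}, Step 2 and \eqref{est1},
\[
\frac{|X|}{V_v}(r,w)\le Cv^{-c}+\exp\big(Cv^{1/100}\ln v-cv^{1/75}\big)+\frac{C\ln^7v}{n_1}.\qedhere
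\]
\end{proof}

\section{Extension to small $v$}\label{sec:small}

\begin{prop}\label{small}
There are $\epsilon_0>0$ and a continuous function $\mathcal C:[0,\infty)\to(0,\infty)$ with $\mathcal C(0)=1$ such that, uniformly in $w$ and $0\le v\le t^{\epsilon_0}$,
\[
U_v(r,w)=\mathcal C(v)V_v^0(r,w)\big(1+O(t^{-c})\big).
\]
\end{prop}
\begin{proof}
Let $H=U_v/V^0_v$. Take $t_1=r_1^{3/2}$ large, $v\le t_1^{1/10}$ and $t\ge t_1^2$. At clock $r_1$, $H$ is a $\pi$-periodic function of $\theta$; let $\bar H>0$ be its mean. The function $U_v$ is monotone, and $\ln V_v^0$ is $C(1+v)$-Lipschitz in $\theta$ by \eqref{smallv}. So the total variation of $H$ is at most $C(1+v)\bar H$.

Let $\QQ$ be the measure \eqref{Q} for $V^0_v$, and let $1\le|j|\le t_1^{1/10}$. By \eqref{smallv}, at every clock $\varrho\ge r_1$ the ratio $V^0_{v+2\pi\im j}/V_v^0$ equals
\[
\varrho^{-3hj^2/2}\,\e^{-2\im j\theta}\big(1+O(t_1^{-1/2})\big)
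\]
times a deterministic phase. Lemma \ref{tilt} with $X=V^0_{v+2\pi\im j}$ now gives
\[
\big|\EE^\QQ\e^{-2\im j\theta(r_1)}\big|\le C\big(t_1^{-h}+t_1^{-1/2}\big).
\]
By the Erd\H os--Tur\'an inequality, the law of $\theta(r_1)$ modulo $\pi$ has discrepancy $O(t_1^{-c_1})$ for some $0<c_1\le1/10$. Lemma \ref{tilt} with $X=U_v$ and Koksma's inequality \cite{KuN} then give
\[
H(r,w)=\bar H\big(1+O(t_1^{-c_1/2})\big)\qquad\text{for }v\le t_1^{c_1/2},\ t\ge t_1^2.
\]
So $H$ converges to a positive limit $\mathcal C(v)$, locally uniformly in $v$. Taking $t_1=t^{1/2}$ gives the rate. For $v=0$ we have $H=1$.
\end{proof}

\section{Evaluation of $\mathcal C(v)$}\label{sec:const}

\begin{prop}\label{quad}
The function $\ln\mathcal C(v)+\ln|\Gamma_2(1+\im b)|^2$ is a polynomial in $v$ of degree at most two.
\end{prop}

Let $\PP_v$ be the law tilted by $\e^{-vN(s)}$, so that $\EE_vN(s)=-\partial_v\ln F_v$. We split $N(s)$ into a mesoscopic average and a local remainder. The mean of the average is affine in $v$. The mean of the remainder is the same as in the circular ensemble, where the Morris integral is available.

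In this section $v$ lies in a compact subset of $(0,\infty)$, on which constants may depend. We let $r\in[r_*,r_*+1]$ and $r_*\to\infty$, and all error terms are uniform. An \emph{affine} term is an affine function of $v$ whose coefficients may depend on $r_*$. With a small $\delta>0$, put
\[
\Upsilon=r_*^\delta,\qquad\tau_1=\ln\Upsilon,\qquad\xi_0=\Upsilon^{1/10},\qquad\eta=\Upsilon^{1/30}.
\]
We average against the probability density
\[
\mathsf p(\xi)=\frac{2\eta}{\pi(\xi^2+\eta^2)}-\frac{2\eta}{\pi(\xi^2+4\eta^2)},
\]
which is twice the Poisson kernel at height $\eta$ minus the Poisson kernel at height $2\eta$. Since $\mathsf p\le C\eta^3\xi^{-4}$,
\begin{equation}\label{ptail}
\int_{|\xi|>\xi_0}\mathsf p(\xi)|\xi|^{3/2}\,\dd\xi=O(\Upsilon^{-1/20}).
\end{equation}

\subsection{A comparison diffusion}
For $|\xi|\le\xi_0$ let $\psi(\tau)$, with $\psi(0)=0$, be the diffusion with generator
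\[
\mathcal G=\xi\e^{-\tau}\partial_\psi+2h(1-\cos\psi)(\partial_\psi^2-b\,\partial_\psi).
\]
This is a Hua--Pickrell phase diffusion, see \cite{LV}. Put
\[
\mathsf s(2\pi l+x)=l+\frac{\e^{bx}-1}{\e^{2\pi b}-1}\quad(l\in\mathbb Z,\ 0\le x<2\pi),\qquad\mathfrak m(\xi)=\EE\,\mathsf s(\psi(\tau_1)).
\]
Let $g$ solve $(\partial_\tau+\mathcal G)g=0$ on $[0,\tau_1]$, with $g(\tau_1,\cdot)$ equal to $\mathsf s$ mollified at scale $1/\Upsilon$. Then $g(0,0)=\mathfrak m(\xi)+O(1/\Upsilon)$. The drift and the noise coefficient $\sqrt{8h}\sin(\psi/2)$ have bounded $\psi$-derivatives. Differentiating the stochastic flow shows that each derivative of $g$ is $O(\Upsilon^C)$, with $C$ independent of $\delta$.

\begin{lem}\label{endlem}
Let $\mathcal K:\mathbb R\to\mathbb Z$ be a random nondecreasing function with $\mathcal K(\psi+2\pi)=\mathcal K(\psi)+1$. Suppose that $\mathcal K(0)\ge0$ a.s.\ or $\mathcal K(0)\le0$ a.s., and that $\EE\,\e^{v\mathcal K(\psi)}=\e^{b\psi}(1+O(\epsilon))$ for all $\psi$. Then
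\[
\EE\,\mathcal K(\psi)=\mathsf s(\psi)+O\big(\epsilon^{1/2}(1+|\psi|+\|\mathcal K(\psi)\|_2)\big).
\]
\end{lem}
\begin{proof}
The sign condition gives $\EE|\e^{v\mathcal K(0)}-1|=O(\epsilon)$, so $\EE[1+\e^{v\mathcal K(0)};\mathcal K(0)\ne0]=O(\epsilon)$. Let $\psi=2\pi l+x$. We have $\mathcal K(x)\le\mathcal K(0)+1$, and $\mathcal K(x)\in\{0,1\}$ when $\mathcal K(0)=0$. The exponential moment at $x$ then forces $\PP(\mathcal K(0)=0,\ \mathcal K(x)=1)=\mathsf s(x)+O(\epsilon)$. On the event $\mathcal K(0)\ne0$ use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The mesoscopic average at the soft edge}
Consider the points $a_i=M^{2/3}(\lambda_i-2)$ of \eqref{gbe}. Let $N_M$ be their counting function and $F_M=\EE\,\e^{-vN_M(s)}$, and tilt by $\e^{-vN_M(s)}$. We always take $M\to\infty$ first. Put
\[
G(z)=\sum_i\frac1{z-a_i},\quad Q(z)=\sqrt{z(4+M^{-2/3}z)},\quad G_0=M^{1/3}+\frac{M^{-1/3}z-Q}2,\quad\Delta=G-G_0.
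\]
The local law \cite[Theorem 1.1]{BMP} gives, for all $j\ge1$,
\[
\EE|\Delta(z)|^j\le(Cj/\Im z)^j\qquad\text{if }0<\Im z\le cM^{2/3},\quad-4M^{2/3}\le\Re z\le\Im z.
\]
The squared $L^2$ norm of the tilting density tends to $F_{2v}/F_v^2$, which is at most $t^C$ by Proposition \ref{small}. H\"older's inequality with $j\asymp\ln t$ and Cauchy's formula give
\begin{equation}\label{local}
\EE_v|\Delta|^2+\EE_v|\partial_z\Delta|\le Cy^{-2}\ln^2t,\qquad z=s+\im y,\quad0<y\le cM^{2/3}.
\end{equation}
For larger $y$ we use rigidity \cite{BEY}: for each $\epsilon>0$, outside an event of probability $\e^{-M^c}$, every $\lambda_i$ is within $M^{-2/3+\epsilon}\min(i,M+1-i)^{-1/3}$ of its semicircle quantile. This gives \eqref{local} for $y\ge cM^{2/3}$, with $M^{C\epsilon}$ in place of $\ln^2t$.

Put $s_\xi=s+\xi/(2\sqrt r)$. At most $2y|\Im G(s+\im y)|$ points lie within distance $y$ of $s$, and there are only $M$ points in all. So \eqref{local} implies
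\begin{equation}\label{L2}
\EE_v|N_M(s)-N_M(s_\xi)|^2\le C(1+|\xi|)^3\ln^2t,\qquad\xi\in\mathbb R.
\end{equation}
By Fatou's lemma the same bound holds for $N$. By uniform integrability, $\EE_v[N_M(s)-N_M(s_\xi)]$ converges to its limiting value as $M\to\infty$.

Integration by parts along the vector field $(z-a_i)^{-1}$ gives the loop equation
\[
Q\,\EE_v\Delta=\EE_v\big[\Delta^2+(1-h)\,\partial_z(\Delta+G_0)\big]-\frac{h\,\partial_s\ln F_M}{z-s},
\]
where the last term comes from the jump of the tilt at $s$. The Poisson average of $N_M$ at $s+\im y$ is $\frac M2-\frac1\pi\int_y^\infty\Re G(s+\im y')\,\dd y'$. Take $y=\eta/(2\sqrt r)$. Since $|Q|\ge c\sqrt{|z|}$, we obtain
\[
\EE_v\int\mathsf p(\xi)N_M(s_\xi)\,\dd\xi=J_0(s)+J_1(s)\,\partial_s\ln F_M+O(\eta^{-1}\ln^2t).
\]
Here $J_0$ and $J_1$ do not depend on $v$, and
\[
J_1=\frac h\pi\Re\Big(2\int_y^\infty-\int_{2y}^\infty\Big)\frac{\dd y'}{\im y'Q(s+\im y')}=O(r^{-1/2}\ln t),\qquad\partial_sJ_1=O(r^{-3/2}\ln t).
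\]
Now integrate over $r\in[r_*,r_*+1]$. We have $\partial_s\ln F_M\ge0$. By Proposition \ref{small}, its integral is in the limit $O(\sqrt r)$, and is linear in $v$ up to $o(1)$. Together with \eqref{ptail} and \eqref{L2}, this gives
\begin{equation}\label{meso}
\int_{r_*}^{r_*+1}\Big(\EE_vN(s)-\int_{|\xi|\le\xi_0}\mathsf p(\xi)\,\EE_v\big[N(s)-N(s_\xi)\big]\dd\xi\Big)\dd r=\text{affine}+o(1).
\end{equation}

\subsection{The local remainder at the soft edge}
\begin{lem}\label{micro}
If $\delta$ is small, then $\EE_v[N(s)-N(s_\xi)]=\mathfrak m(\xi)+o(1)$ for $|\xi|\le\xi_0$.
\end{lem}
\begin{proof}
Write the two solutions of \eqref{sde} for $s$ and $s_\xi$ as $\sqrt\varrho\cot\theta$ and $\sqrt\varrho\cot\tilde\theta$. Here $\varrho$ is the clock of the first, and the angles are continuous and start at $0$. Explosions are crossings of $\pi\mathbb Z$. In the time $\tau$ defined by $\varrho=r\e^{-2\tau}$,
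\begin{align*}
\dd\theta&=\big(2\varrho^{3/2}+\mathsf a(\theta)\big)\dd\tau-2\sqrt h\sin^2\theta\,\dd\hat B,\\
\dd\tilde\theta&=\big(2\varrho^{3/2}+\mathsf a(\tilde\theta)-\xi\e^{-\tau}\sin^2\tilde\theta\big)\dd\tau-2\sqrt h\sin^2\tilde\theta\,\dd\hat B,
\end{align*}
where $\mathsf a$ is a trigonometric polynomial and $\hat B$ is a Brownian motion. By Proposition \ref{small}, up to time $\tau_1$ the measure $\PP_v$ has density $1+O(t^{-c})$ with respect to the measure $\QQ$ of $V^0_v$. Under $\QQ$, by \eqref{smallv}, $\hat B$ has drift $4b\sqrt h\sin^2\theta+O(\varrho^{-3/2})$.

Put $\psi=2(\theta-\tilde\theta)$. Up to $O(\varrho^{-3/2})$, its generator $\mathcal G^\theta$ under $\QQ$ has coefficients that are trigonometric polynomials in $\theta$. Averaging over $\theta$ at fixed $\psi$ gives drift $\xi\e^{-\tau}-2hb(1-\cos\psi)$ and variance $8h\sin^2(\psi/2)$. So the average of $\mathcal G^\theta$ is $\mathcal G$, and there is a function $g_1$, periodic in $\theta$, with $\partial_\theta g_1=(\mathcal G-\mathcal G^\theta)g$. By It\^o's formula, $g+g_1/(2\varrho^{3/2})$ has drift $O(\Upsilon^C/t)$. Since $\|\psi(\tau_1)\|_2=O(\xi_0)$, we conclude that $\EE_v\,\mathsf s(\psi(\tau_1))=\mathfrak m(\xi)+o(1)$.

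Now condition on the past at time $\tau_1$. Let $\mathcal K(\psi)$ be the value that $N(s)-N(s_\xi)$ takes when $\tilde\theta(\tau_1)=\theta(\tau_1)-\psi/2$. Since solutions stay ordered, $\mathcal K$ is nondecreasing, $\mathcal K(\psi+2\pi)=\mathcal K(\psi)+1$, and $\xi\mathcal K(0)\ge0$. The factor $\e^{v\mathcal K}$ replaces the tilt at $s$ by the tilt at $s_\xi$. So at time $\tau_1$,
\[
\EE_v\big[\e^{v\mathcal K(\psi)}\,\big|\,\text{past}\big]=\e^{v\lfloor\theta/\pi\rfloor-v\lfloor\tilde\theta/\pi\rfloor}\,\frac{U_v(\varrho+s-s_\xi,\sqrt\varrho\cot\tilde\theta)}{U_v(\varrho,\sqrt\varrho\cot\theta)}=\e^{b\psi}\big(1+O(\xi_0/\Upsilon)\big),
\]
by Proposition \ref{small} and \eqref{smallv}. Apply Lemma \ref{endlem} and \eqref{L2}. The error is $O\big((\xi_0/\Upsilon)^{1/2}\xi_0^{3/2}\ln t\big)=o(1)$.
\end{proof}

\subsection{The circular ensemble}
\begin{lem}\label{circle}
If $\delta$ is small, then $\int_{|\xi|\le\xi_0}\mathsf p(\xi)\mathfrak m(\xi)\,\dd\xi=\partial_v\ln|\Gamma_2(1+\im b)|^2+\textup{affine}+o(1)$.
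\end{lem}
\begin{proof}
Now let $M=\lfloor r_*\rfloor$, and let $\theta_1,\dots,\theta_M\in(0,2\pi)$ be the circular $\beta$-ensemble. Put $\mathcal P(z)=\prod_i(1-z\e^{-\im\theta_i})$. Let $\mathcal N(\theta)$ count the points in $(0,\theta]$, extended by $\mathcal N(\theta+2\pi)=\mathcal N(\theta)+M$. With $\ln\mathcal P$ analytic in the disc and zero at the origin,
\begin{equation}\label{count}
\pi\mathcal N(\theta)-M\theta/2=\Im\ln\mathcal P(1)-\Im\ln\mathcal P(\e^{\im\theta}).
\end{equation}
By \cite{KN,KS,BNR}, the ensemble can be built from independent rotation invariant variables $\alpha_{M-1},\dots,\alpha_0$, with $|\alpha_j|^2\sim\mathrm{Beta}(1,j/h)$ and $|\alpha_0|=1$, as follows. Let $\psi_M=\theta$ and
\[
\psi_j=\psi_{j+1}+\theta-2\arg(1-\alpha_j\e^{\im\psi_{j+1}})+2\arg(1-\alpha_j).
\]
Then $\ln\mathcal P(\e^{\im\theta})=\sum_j\ln(1-\alpha_j\e^{\im\psi_{j+1}})$, and hence $2\pi\mathcal N(\theta)=\psi_0-\theta$.

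Tilt the law by $\e^{b\sum(\theta_i-\pi)}=\prod_j\e^{-2b\arg(1-\alpha_j)}$, and write $\EE^\circ$ for the tilted expectation. The $\alpha_j$ stay independent, and
\[
\EE^\circ\alpha_j=\frac{\im hb}j+O(j^{-3/2}),\qquad\EE^\circ|\alpha_j|^2=\frac hj+O(j^{-3/2}),\qquad|\EE^\circ\alpha_j^2|+\EE^\circ|\alpha_j|^3=O(j^{-3/2}).
\]
Summing the conditional means and variances of the increments gives
\begin{equation}\label{circL2}
\|\mathcal N(\theta)-M\theta/2\pi\|_2=O(\ln M).
\end{equation}

Take $\theta=\xi/M$ with $|\xi|\le\xi_0$, and use the time $\tau=\ln(M/j)$. Up to $O(\Upsilon^Cj^{-3/2})$, an increment of $\psi$ has conditional mean $(\xi\e^{-\tau}-2hb(1-\cos\psi))/j$ and second moment $4h(1-\cos\psi)/j$. By Taylor's formula, each increment of $g(\tau,\psi_j)$ has mean $O(\Upsilon^Cj^{-3/2})$. So $\EE^\circ\mathsf s(\psi_{j_1})=\mathfrak m(\xi)+o(1)$ at $j_1=\lceil M/\Upsilon\rceil$.

Each step of the recursion is nondecreasing in $\psi_{j+1}$, commutes with translation by $2\pi$, and sends $0$ to $\theta$. By rotation invariance, $\EE^\circ[\e^{b(\psi_j-\psi_{j+1}-\theta)}\mid\psi_{j+1}]=1$. So Lemma \ref{endlem} applies to $\mathcal N$ as a function of $\psi_{j_1}$, with $\epsilon=\xi_0/\Upsilon$. Using \eqref{ptail} and \eqref{circL2}, we find
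\begin{equation}\label{circ1}
\int_{|\xi|\le\xi_0}\mathsf p(\xi)\mathfrak m(\xi)\,\dd\xi=\int_{\mathbb R}\mathsf p(\xi)\,\EE^\circ\mathcal N(\xi/M)\,\dd\xi+o(1).
\end{equation}
By \eqref{count} and the Poisson formula, the integral on the right equals
\begin{equation}\label{circ2}
\pi^{-1}\,\EE^\circ\,\Im\big[\ln\mathcal P(1)-2\ln\mathcal P(\e^{-\eta/M})+\ln\mathcal P(\e^{-2\eta/M})\big].
\end{equation}

Let $G=-z\,\partial_z\ln\mathcal P$. Integrate by parts along the vector field $z/(\e^{\im\theta}-z)-z/(1-z)$, which vanishes at the jump of the tilt. This gives
\[
(M+\im hb)\,\EE^\circ G=\frac{\im hbMz}{1-z}-\EE^\circ\big[G^2+(h-1)z\,\partial_zG\big].
\]
By \eqref{circL2}, the last expectation is $O(|z|(1-|z|)^{-2}\ln^2M)$. Hence, at the two points $z$ in \eqref{circ2},
\[
\EE^\circ\,\Im\ln\mathcal P(z)=hb\ln(1-z)+O(\eta^{-1}\ln^2M),
\]
which is affine up to $o(1)$. Finally, the Morris integral \cite[Chapter 4]{Fo} gives the normalization of the tilt:
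\[
\mathcal M=\EE\,\e^{-2b\,\Im\ln\mathcal P(1)}=\prod_{j=0}^{M-1}\frac{\Gamma(1+j/h)^2}{|\Gamma(1+j/h+\im b)|^2}.
\]
By \eqref{G2a} and \eqref{G2b},
\[
\EE^\circ\,\Im\ln\mathcal P(1)=-\tfrac12\partial_b\ln\mathcal M=\tfrac12\partial_b\ln|\Gamma_2(1+\im b)|^2-hb\ln(M/h)+o(1).
\]
Insert these values in \eqref{circ1} and \eqref{circ2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quad}]
By \eqref{meso} and Lemmas \ref{micro} and \ref{circle},
\[
-\partial_v\int_{r_*}^{r_*+1}\ln F_v(r)\,\dd r=\partial_v\ln|\Gamma_2(1+\im b)|^2+\text{affine}+o(1).
\]
By Proposition \ref{small} and \eqref{smallv}, the integral on the left is $\ln\mathcal C(v)$ plus a quadratic polynomial plus $o(1)$. Integrating in $v$, we see that on each compact subinterval of $(0,\infty)$ the function in the statement is a limit of quadratic polynomials. So it is one itself. It is continuous at $0$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:end}

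\subsection{The constants}
By the definitions of $\mathcal B$ and $\Phi_1$,
\[
\mathcal B(v)\,\e^{\Phi_1(v)}=\frac{\Gamma_2(1)^2}{|\Gamma_2(1+\im b)|^2}\,(8/h)^{hb^2}\e^{-mv/2}.
\]
So Proposition \ref{quad} and $\mathcal C(0)=1$ give $\mathcal C(v)=\mathcal B(v)\exp(\Phi_1(v)+\alpha v+\alpha'v^2)$ for some constants $\alpha,\alpha'$.

Fix a large $v$ and let $r\to\infty$ in Proposition \ref{osc}. Then $\vartheta(0)\to1$, and comparison with Proposition \ref{small} gives $\mathcal C(v)=\mathcal A\,\e^{\Phi_1(v)}(1+O(v^{-c}))$. Since $\mathcal B(v)\to\mathcal A_\beta$ as $v\to\infty$, it follows that $\alpha=\alpha'=0$ and $\mathcal A=\mathcal A_\beta$. By \eqref{Adef} we then have $c_0=\tau_\beta$.

\subsection{Proof of Theorem \ref{thm2}}
The first case is Proposition \ref{few}. In the second case $v_k\ge ct^\epsilon/\ln t$ and $n\ge2v_k^{1/150}$. Fourier inversion in Proposition \ref{osc}, at $v=v_k$, gives
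\[
\e^{-kv_k}f_k=\mathcal A_\beta\,\e^{\Phi(r,v_k)}\big(\varphi_\Sigma(0)+O(v_k^{-c})\big).
\]
Since $\varphi_\Sigma(0)\ge c/\sqrt{\ln t}$, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm1}}
If $v\ge\kappa t-t^{1/100}$, then $\e^{-v}\Xi_{k_*/h}\le\e^{-k_*}$. By \eqref{crude} the terms with $k>k_*$ are negligible, and Proposition \ref{few} gives \eqref{mainB}.

If $0<v\le t^{\epsilon_0}$, then $\vartheta(0)=1+O((v/t)^h)$. Since $\mathcal C=\mathcal B\e^{\Phi_1}$, formula \eqref{mainA} is Proposition \ref{small}.

Finally, let $t^{\epsilon_0}\le v\le\kappa t-t^{1/100}$. By \eqref{sep} and the convexity of $n$ in $v$, we have $n\ge ct^{1/100}/\ln t$ and $2t/3\pi-n\ge cv$. So for $|k-n-m|\le\ln^2t$, Theorem \ref{thm2} and Lemma \ref{saddle}(a) give
\[
\e^{-vk}f_k=\mathcal A_\beta\,\e^{\Phi(r,v)}\varphi_\Sigma(k-n-m)\big(1+O(t^{-c})\big).
\]
By Proposition \ref{osc} and \eqref{est2}, the remaining terms have sum at most
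\[
\e^{-\ln^2t}\sum_\pm\e^{\pm(n+m)}F_{v\pm1}(r)\le t^C\e^{-\ln^2t}\,\e^{\Phi(r,v)}.
\]
Since $c/\ln t\le\Sigma\le C\ln t$, we have $\vartheta(0)\ge t^{-C}$. So this sum is negligible, and so is the corresponding tail of the first series in \eqref{theta}. All terms are positive. Summing over $k$ and using $\mathcal B(v)=\mathcal A_\beta(1+O(1/v))$ proves \eqref{mainA}.\qed

\end{document}
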